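# Marginal irrelevance of frustration in the two-dimensional ±J Ising model, and the universal law of its domain wall fluctuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the square-lattice Ising model with a small fixed concentration $x$ of antiferromagnetic bonds. Using an exact resampling transformation, we prove that there is a temperature at which the model flows to the pure critical point. At this temperature the domain wall free energy of the $L\times L$ torus tends to its pure value. Its sample-to-sample fluctuations are asymptotically Gaussian, with standard deviation $1.015\ldots/\sqrt{\ln L}$. The amplitude is found in closed form and does not depend on $x$. We also determine the crossover to this law.

## I. Introduction

Bond disorder in the two-dimensional Ising model is the marginal case of the Harris criterion [1]. The field theory of Dotsenko and Dotsenko, Shalaev, Shankar and Ludwig [2] predicts that its effective variance decays as the inverse logarithm of the length scale. Sørensen [3] asked whether this survives frustration. He computed the domain wall free energy [4] with one antiferromagnetic bond on tori up to $L=48$. He then fitted the slope in $x$ of its relative fluctuation to $(\ln L)^{0.36}L^{-0.07}$ and inferred that frustration is irrelevant. Later simulations of the ±J model support irrelevance with universal logarithmic corrections [5].

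The rigorous results we know of concern ferromagnets. Mahfouf and Avérous treat disorder that vanishes with the mesh [6]. Preprints by OpenAI [7] prove quenched convergence of interfaces to SLE for bonds $1+\varepsilon\xi$, with $\xi$ bounded and centered and $\varepsilon$ small and fixed. Their estimates are formulated for general local potentials and include a one-loop recursion for the disorder variance. Their theorems do not cover negative bonds. A companion paper obtains logarithmic growth of relative spin correlation moments, assuming certain estimates for the pure model [8].

Here we treat the frustrated model at fixed concentration. We prove irrelevance and find the limiting law of the domain wall fluctuations, with its amplitude. The overall plan is that of [7]: perturb the critical Ising measure, follow a conserved energy charge, and tune the temperature by shooting. Our Lemma 1 also appears in [9]. No result of [7–9] is used as an input. Our transformation is deterministic and translation invariant, and we read off the flow from the domain wall free energy itself.

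## II. Method

The Hamiltonian is $-\sum_{e=\{y,z\}}J_e\sigma_y\sigma_z$. The $J_e$ are independent, equal to $-1$ with probability $x$ and to $1$ otherwise. Square brackets denote the disorder average. Let $Z_+$ and $Z_-$ be the partition functions of the $L\times L$ torus without and with an antiperiodic seam, and put $\Delta_L=\ln(Z_+/Z_-)$. Define

$$K=\tfrac12\ln(1+\sqrt2),\qquad \Delta^*=\ln(1+2^{3/4}),\qquad d=\frac{\sqrt{\pi/2}}{\Gamma(3/4)^2}\,\frac{2+2^{3/4}}{1+2^{3/4}}=1.1458\ldots$$

**Theorem.** *There is $x_0>0$, and for each $0<x<x_0$ an inverse temperature $\beta(x)$, at which the following hold. Also $\beta(x)\to K$ as $x\to0$.*

1. *As $L\to\infty$, $[\Delta_L]=\Delta^*+O(1/\ln L)$.*
2. *As $L\to\infty$, $\operatorname{Var}\Delta_L\sim \pi d^2/(4\ln L)$, and $\sqrt{\ln L}\,(\Delta_L-\Delta^*)$ converges in law to a centered Gaussian of variance $\pi d^2/4$.*
3. *As $x\to0$, uniformly in $L\ge\exp(x^{-1/6})$,*
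$$\operatorname{Var}\Delta_L=(1+o(1))\,\frac{4d^2x}{1+\frac{16}{\pi}x\ln L}.$$

**Notation.** Let $\mu$ be the pure critical measure in the plane, and $\langle\cdot\rangle_\pm$ the pure critical measures on the two tori. Write $s_e=\sigma_y\sigma_z$, including the sign of the seam, and $\epsilon_e=s_e-1/\sqrt2$. Let $\epsilon_z$ be the average of the four $\epsilon_e$ at the site $z$.

All local functions are even under the global spin flip. They are therefore functions of the $s_e$ and can be placed on either torus. Let $B_r(z)=z+[-r,r]^2$ and $B_r=B_r(0)$. Let $P_B$ be the pure conditional expectation given the spins outside $B$. The norm $\|h\|$ is the supremum over spins, and $\|h\|_p=[\|h\|^p]^{1/p}$.

**The transformation.** An *interaction at scale $\ell$* is a family $h_i$, with $i=(z,n)$, $z\in\mathbb Z^2$, $n\ge1$, and $\mu(h_i)=0$. The term $h_{z,n}$ depends only on spins and couplings in $B_{n\ell}(z)$, which we call its support. The dependence is covariant under all lattice symmetries. Terms with $n=1$ are *short* and written $h_z$; the others are *tails*. We start at $\ell=1$ with no tails and

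$$h_z=\tfrac12\sum_{e\ni z}(\beta J_e-K)\epsilon_e .$$

Put $R=b\ell$ and $\ell'=NR=M\ell$, where $N=10^5$ and $b$ is a large integer. Let $\hat h_i=h_i+\|h_i\|\ge0$ and $f_i=e^{\hat h_i}-1\ge0$. For a finite set $S$ of terms, let $B(S)$ be the union of the boxes $B_R(z)$ over its short terms. For a finite family $\mathcal A$ put

$$w(S)=P_{B(S)}\prod_{i\in S}f_i,\qquad \Xi=\sum_{S\subset\mathcal A}w(S).$$

Conditional expectations preserve averages, so $\Xi$ and $\exp\sum_{\mathcal A}\hat h_i$ have the same average under $\mu$ or $\langle\cdot\rangle_\pm$. Call $B_{R+n\ell}(z)$ the *territory* of $(z,n)$. The weight $w$ factorizes over sets with disjoint territories.

To distribute $\ln\Xi$ among the terms, we switch them on in order of increasing $n$. Let $\pi_{n,t}$ be the law on sets $S\subset\mathcal A$ of terms of index at most $n$, with weight $w(S)$ times a factor $t$ for each term of index $n$. For $i=(z,n)$ set

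$$v_i^{\mathcal A}=\int_0^1\pi_{n,t}(i\in S)\,\frac{dt}t,\qquad\text{so that}\qquad \sum_{i\in\mathcal A}v_i^{\mathcal A}=\ln\Xi. \tag{1}$$

Let $v_i^{(r)}$ be this function for the family of all terms with territory in $B_{rR}(z)$. It is zero if $i$ is not in that family. Put $V_z^{(r)}=\sum_nv_{z,n}^{(r)}$. The interaction at scale $\ell'$ is

$$h'_{z,n}=\operatorname*{avg}_{y\in B_{\ell'/2}(z)}\left(V_y^{(nN/2)}-V_y^{((n-1)N/2)}\right)-\text{its }\mu\text{-mean}. \tag{2}$$

It has the required support and covariance. Each term is given by a finite formula, continuous in $\beta$.

## III. Results – Pure System

**Lemma 1.** *Let $R\ge2r$. Pin any set of spins in the critical annulus between $B_r$ and the complement of $B_R$. As a function of the inner and outer spins, its partition function satisfies, uniformly in the pinning,*
$$Z(\sigma',\sigma'')=Z_1(\sigma')Z_2(\sigma'')\exp O((r/R)^c),\qquad c>0.$$

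*Proof.* Marginals of ferromagnetic measures satisfy the FKG lattice condition. Hence
$$\ln\frac{Z(\sigma',\sigma'')Z(-,-)}{Z(\sigma',-)Z(-,\sigma'')}$$
lies between $0$ and its value $4J$ at $(+,+)$. Merge each boundary into one spin, and add fields that make both spins unbiased. Their covariance is then $\tanh J$.

In any ferromagnet with arbitrary fields, including infinite ones, the covariance of two spins is at most their zero-field correlation [10]. Here that correlation is at most the wired FK probability of crossing the annulus. By the crossing bounds of [11], which are uniform in boundary conditions, this probability is bounded away from $1$ and is $O((r/R)^c)$. ∎

The weights inside and outside the annulus play no role, so they may be frustrated.

**Lemma 2.** *There is a linear functional $a$, the energy charge, with the following properties. Let $f$ be supported in $B_r$, let $R\ge2r$ and $B\supset B_R$. Then*

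$$|a(f)|\le Cr\,\mu|f|,\qquad \|P_Bf-\mu f\|\le C\frac rR\,\mu|f|, \tag{3}$$

$$\|P_B(f-\mu f-a(f)\epsilon_0)\|\le C\left(\frac rR\right)^{2}\mu|f|. \tag{4}$$

*If $f$ has the symmetries of the square, the exponent $2$ in (4) becomes $3$.*

*Proof.* It suffices to take $B=B_R$. We take $R/r$ large, since Lemma 1 then covers the remaining cases.

*Step 1: fermions.* We use the transfer matrix solution [12]. The transfer matrix is $W^{1/2}VW^{1/2}$, with $W=\exp(K\sum\sigma_j^z\sigma_{j+1}^z)$ and $V\propto\exp(K\sum\sigma_j^x)$. The fermions $\psi_j=\sigma_j^z\prod_{i<j}\sigma_i^x$ and $\chi_j=i\psi_j\sigma_j^x$ are inserted between two factors $W^{1/2}$. A horizontal bond variable is $i\psi_{j+1}\chi_j$. A vertical one is $\sqrt2-\sigma^x_j$ inserted next to $V$, that is,

$$\sqrt2+i(\psi_j\cosh K\pm i\chi_{j-1}\sinh K)(\chi_j\cosh K\mp i\psi_{j+1}\sinh K). \tag{5}$$

The fermions obey Wick's theorem. They are propagated between rows by a finite-range matrix $\mathcal U$. This matrix fixes constants, and $\mathcal U+\mathcal U^{-1}$ is $4$ minus the two unit shifts. Solutions of the propagation equation are therefore discrete harmonic. The propagator at displacement $(j,t)$ is

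$$G=\frac1\pi\left(\frac{\Pi}{t-ij}+\frac{\Pi'}{t+ij}\right)+O\!\left(\frac1{j^2+t^2}\right), \tag{6}$$

with complementary rank-one projections $\Pi,\Pi'$. For bonds at Euclidean distance $r$, this gives

$$\mu(\epsilon_e\epsilon_{e'})=\pi^{-2}r^{-2}+O(r^{-3}). \tag{7}$$

Since $G$ is a Green function of the propagation equation, cutting off a solution $u$ at $\partial B_\rho$ gives the Cauchy formula $u=GQu$ well inside $B_\rho$. The matrix $Q$ has bounded entries and bounded range. It is supported within bounded distance of $\partial B_\rho$.

Let $\tau$ be the bond variables in $B_r$, and $\tau'$ those on the circuit surrounding $B_R$. The indicator of $\tau$ is a product of factors affine in fermion bilinears. After division by $\mu(\tau)$, it is the normal-ordered exponential of a quadratic form with an antisymmetric matrix $T$. Wick's theorem thus survives the conditioning, with propagator $G+\Gamma$, where $\Gamma=-G^{\mathsf T}TG$. Define $\Gamma'$ likewise from $\tau'$. Both are antisymmetric and solve the propagation equation away from the conditioned bonds.

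*Step 2: uniform bounds.* For a large constant $C_1$ we claim

$$|\Gamma|\le C/r\ \text{ near }\partial B_{C_1r},\qquad |\Gamma'|\le C/R\ \text{ on }B_{R/C_1}. \tag{8}$$

Let $O$ be an even operator on a row segment $I$, surrounded by a concentric box of twice its length. Fix the spins on the boundary of the box and on the rest of the row. Inserting $O$ produces the factor $(\Psi_+,O\Psi_-)/(\Psi_+,\Psi_-)$, where $\Psi_\pm$ are the weights of the two half-boxes as functions of the spins on $I$. After reflection, the halves differ only in their distant boundary spins. By Lemma 1, $\Psi_+/\Psi_-$ is constant up to a bounded factor. The insertion therefore equals a function of the boundary spins bounded by $C\|O\|_{\rm op}$.

Let $\rho=C_1r$ for $\Gamma$, and $\rho=R/C_1$ for $\Gamma'$. Take two segments of length $\rho/1000$ in $B_{4\rho}\setminus B_{\rho/4}$, at distance at least $\rho/10$. On each, take for $O$ a product of two $\ell^2$-normalized linear combinations of fermions. By Lemma 1, the conditioning changes the covariance of these two operators by $O(C_1^{-c})$.

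By Wick's theorem, this covariance is, up to sign, a $2\times2$ minor of the block of the propagator between the segments. So all such minors are within $O(C_1^{-c})$ of their pure values. By (6), the pure block is bounded and approximates an integral operator of infinite rank. By compactness in the positions of the segments, it has three singular values bounded below.

Compress the conditioned block to the corresponding three-dimensional subspaces. For large $C_1$, all singular values of its second exterior power are bounded below. Hence the second singular value of the conditioned block is bounded below. The product of its first two singular values is bounded above, so the block has bounded operator norm.

A harmonic function equals an average, with weights $O(\rho^{-2})$, over a small box of size proportional to $\rho$. Apply this in both variables and use the operator bound row by row. The conditioned propagator is then $O(1/\rho)$ at pairs of points in the annulus separated by at least $\rho/8$. The same holds for $G$, and hence for $\Gamma$ and $\Gamma'$. These are harmonic across the diagonal, so the maximum principle gives (8).

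*Step 3: expansion.* Wick's theorem and the Cauchy formula on $\partial B_{C_1r}$ give

$$\frac{\mu(\tau\mid\tau')}{\mu(\tau)}=\sum_I\operatorname{Pf}T_I\operatorname{Pf}\Gamma'_I=\det(1-T\Gamma')^{1/2}=\det(1+\mathcal T\Gamma')^{1/2},$$

where $\mathcal T=Q^{\mathsf T}\Gamma Q$. The last determinant involves $O(r)$ sites. By (8), the Hilbert–Schmidt norms there are $O(1)$ for $\mathcal T$ and $O(r/R)$ for $\Gamma'$.

By harmonicity, $k$-th differences of $\Gamma'$ are $O(R^{-1-k})$. Its constant part at the origin is antisymmetric of rank at most two. This part contributes nothing to the second-order term $\frac18(\operatorname{tr}\mathcal T\Gamma')^2-\frac14\operatorname{tr}(\mathcal T\Gamma')^2$. Thus the ratio equals $1+\frac12\operatorname{tr}\mathcal T\Gamma'+O((r/R)^3)$.

Now expand $\Gamma'$ to first order at the origin. The propagation equation expresses vertical differences through horizontal ones. Five coefficients remain, defined for bounded $j,j'$ by

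$$\Gamma'(\psi_j,\chi_{j'})=\lambda_0+j\lambda_1+j'\lambda_2+O(R^{-3}),\quad \lambda_3=\Gamma'(\psi_0,\psi_1),\quad \lambda_4=\Gamma'(\chi_0,\chi_1).$$

Here $\lambda_0=O(R^{-1})$ and the others are $O(R^{-2})$. Averaging against $f(\tau)\mu(\tau)$ gives

$$P_Bf=\mu f+\sum_{i=0}^4c_i(f)\lambda_i+O\big((r/R)^3\mu|f|\big). \tag{9}$$

The $c_i$ do not depend on $R$. They satisfy $|c_0|\le Cr\mu|f|$, and $|c_i|\le Cr^2\mu|f|$ for $i\ge1$.

*Step 4: symmetry.* Reflection in row $0$ transposes operators, so it reverses the signs of $\lambda_3$ and $\lambda_4$. Work modulo these two coefficients and $O(R^{-3})$. For the two horizontal bonds at the origin, $P_B\epsilon_e$ equals $i(\lambda_0+\lambda_1)$ and $i(\lambda_0-\lambda_2)$. For the vertical bonds, (5) gives $i(\lambda_0-(\lambda_1-\lambda_2)\sinh^2K)$.

It follows that $\lambda_1$ and $\lambda_2$ are combinations of differences $P_B(\epsilon_e-\epsilon_{e'})$ of bonds at the origin. Therefore $\lambda_1,\dots,\lambda_4$ all average to $O(R^{-3})$ over the symmetries of the square. Also $i\lambda_0$ equals $P_B\epsilon_0$ plus a combination of them. Substituting in (9) proves all the assertions. ∎

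Apply Lemma 2 in two distant boxes and use (7). This gives $a(f)=\lim_{e\to\infty}\pi^2|e|^2\mu(f\epsilon_e)$. So $a$ is real, vanishes on constants, and is invariant under lattice symmetries and under every $P_B$. Also $a(\epsilon_e)=1$. We shall need

$$a(\epsilon_y\epsilon_z)=O(|y-z|^{-2}). \tag{10}$$

Indeed, Kramers–Wannier duality sends $\epsilon_e$ to $-\epsilon_{e^*}$, so $a(\epsilon_e\epsilon_{e'})=-a(\epsilon_{e^*}\epsilon_{e'^*})$. By (3) and (4), moving either bond a bounded distance changes this charge by $O(|e-e'|^{-2})$.

**The pure torus.** Kaufman's formula [12] reads
$$Z_\pm=\tfrac12(2\sinh2\beta)^{L^2/2}(Z_3+Z_4\pm Z_2\pm Z_1).$$
At $\beta=K$, the term $Z_1$ vanishes and the other three have zero derivative. Put $e_\pm=L\langle\epsilon_0\rangle_\pm$. Differentiation gives $e_-=-e_+Z_+/Z_-$.

The asymptotics of [13] are $Z_2:Z_3:Z_4=\theta_2:\theta_3:\theta_4$ up to $O(1/L)$, and $e_+\to\theta_2\theta_3\theta_4/(\theta_2+\theta_3+\theta_4)$. For the square torus, $\theta_3=\pi^{1/4}/\Gamma(3/4)$ and $\theta_2=\theta_4=2^{-1/4}\theta_3$. Hence

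$$\Delta_L^{\rm pure}=\Delta^*+O(1/L),\qquad d_L:=e_+-e_-\to d .$$

The value $\Delta^*=0.986485\ldots$ is the amplitude found numerically in [3]. For $f$ supported in a box of radius $r\le L/10$, Lemma 2 gives

$$\langle f\rangle_\pm=\mu f+a(f)e_\pm/L+O\big((r/L)^2\|f\|\big), \tag{11}$$

with exponent $3$ if $f$ is symmetric.

## IV. Results – Disordered System

### A. Locality

Call an interaction *$\eta$-small* if
$$\ell^2\|h_0\|_5\le\eta,\qquad \ell^2\|h_{0,n}\|_5\le\eta^{5n}\quad(n\ge2).$$
Only moments are controlled, so individual terms may be large. Throughout, $\eta$ is small in terms of $b$.

**Lemma 3.** *In the plane or on either torus, $0\le v_i^{\mathcal A}\le C\|h_i\|$. Suppose the interaction is $\eta$-small, $r\ge1$, and $\mathcal A$ contains all terms with territory in $B_{rR}(z)$. Then*

$$\ell^2\sum_n\|v_{z,n}^{\mathcal A}-v_{z,n}^{(r)}\|_5\le\eta^{r/500}. \tag{12}$$

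*Proof.* Call a member of $S$ *visible* if it is a tail, or if it is short and $B_{2R}(z)$ meets the support of no tail in $S$. If $i\notin S$ would be visible when added, then

$$w(S\cup i)\le C\|f_i\|\,w(S). \tag{13}$$

For a tail this is immediate. For a short term, $P_{B(S\cup i)}\prod_Sf_j$ is an average of $w(S)$ over changes of the spins in $B_R(z)\setminus B(S)$. Cover this set by a bounded number of boxes of radius $R/4$ centered in it. Their doubles meet no support of $S$. By Lemma 1, the changes in each box alter $w(S)$ by a bounded factor. This proves (13).

Put $p_i(t)=Ct\|f_i\|/(1+Ct\|f_i\|)$. By (13), prescribed terms are all present and visible with probability at most the product of their $p_i$. To see this, remove the short terms first and then the tails. Both $p_i(1)$ and $\int_0^1p_i(t)\,dt/t=\ln(1+C\|f_i\|)$ are $O(\|h_i\|)$. This gives the first assertion.

For the second we use disagreement percolation [14]. Let $i=(z,n)\in\mathcal A_0\subset\mathcal A$. Sample $S$ and $S'$ independently from $\pi_{n,t}$ for the two families. Let $\mathcal C$ be the component of $i$ in $S\cup S'\cup\{i\}$, where terms are joined when their territories meet. If $\mathcal C\subset\mathcal A_0$, exchanging $S\cap\mathcal C$ and $S'\cap\mathcal C$ preserves the joint weight. Hence

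$$|\Pr(i\in S)-\Pr(i\in S')|\le\Pr(i\in S\cup S',\ \mathcal C\not\subset\mathcal A_0). \tag{14}$$

Take for $\mathcal A_0$ the family defining $v_i^{(r)}$, with $r\ge30n$. Enlarge each territory by $3R$. Every original territory in $S\cup S'$ then lies in the enlarged territory of a visible term. All indices are at most $n$.

The event in (14) therefore yields a chain of visible terms from $B_{15nR}(z)$ to the complement of $B_{rR}(z)$. Their enlarged territories avoid that of $i$. In a minimal chain, only consecutive ones meet. The sum $s$ of their indices is at least $r/20$.

Record the index of each member and the cell of side $R$ containing its center. There are at most $r^2C^s$ records with a given $s$. Keep the odd or the even members, whichever have the larger sum of indices. For a kept cell and index $n'$, the sum of the $p_j(1)$ has disorder average at most $Cb^2\eta^{n'}$. These sums are independent of each other and of $h_i$.

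A union bound now shows that (14) is at most $2p_i(t)\theta$. Here $\theta\le1$ is independent of $h_i$ and does not depend on the spins or on $t$, and

$$[\theta]\le r^2\sum_{s\ge r/20}(Cb^2\eta)^{s/2}\le\eta^{r/100}.$$

So the $n$-th term of (12) is at most $C\eta^{n+r/500}$ when $r\ge30n$. Otherwise it is at most $C\eta^n$. Summing over $n$ proves (12). ∎

By (2) and (12), the new tails satisfy

$$\ell'^2\|h'_{0,n}\|_5\le CM^2\eta^{100(n-1)}\le\eta^{10n}\qquad(n\ge2). \tag{15}$$

### B. One step of the flow

Write $\tilde h=h-[h]$, and define

$$U_p=\ell^2\|h_0\|_p,\qquad \delta=\ell^2[\mu(h_0^2)]^{1/2},\qquad \bar U=\ell^2\|[h_0]\|,$$

$$m=\ell\,[a(h_0)],\qquad \nu=\ell\,[a(\tilde h_0)^2]^{1/2},\qquad \kappa=\ell^6\sup\big|[\tilde h_y(\sigma)\tilde h_{y'}(\sigma')\tilde h_{y''}(\sigma'')]\big|.$$

The last supremum is over sites and spin configurations. For linear functionals $\varphi,\varphi'$ put

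$$g(\varphi,\varphi')=\sum_y[\varphi(\tilde h_0)\varphi'(\tilde h_y)],\qquad g=g(a,a).$$

Thus $m$ measures the distance from criticality, and $g\ge0$ is the running disorder variance.

**Lemma 4.** *Fix $b$ sufficiently large. For an $\eta$-small interaction, put $\zeta=U_4^2+\eta^{10}$. Then for $p=4,5$,*

$$\begin{aligned}
U_p'&\le U_p/10+C(\delta+U_p^2+\eta^{10}), & \delta'&\le\delta/10+C(\nu+|m|+\zeta),\\
\nu'&\le\nu/10+C(\sqrt g+\zeta), & \bar U'&\le\bar U/10+C(|m|+\zeta),\\
\kappa'&\le\kappa/10+C\eta^4, & |m'-Mm|&+|\sqrt{g'}-\sqrt g|\le C\zeta .
\end{aligned} \tag{16}$$

*Suppose also that $\varphi,\varphi'$ vanish on constants and are invariant under translations and conditional expectations. Suppose they are bounded by $\ell\|f\|$ for $f$ supported in a box of radius $\ell'$. Then*

$$|g'(\varphi,\varphi')-g(\varphi,\varphi')|\le C(\kappa+\bar U\eta^2+\eta^4). \tag{17}$$

*Proof.* In this proof $C$ is independent of $b$, while $C_b$ and $O_b$ may depend on it. Old tails contribute $O_b(\eta^{10})$ to $\ell'^2\|h'_0\|_5$. They are covered by the stated errors, and we omit them.

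Put $v_y=v_{y,1}^{(N/2)}$, $P_y=P_{B_R(y)}$ and $u_y=\sum_{y'\in B_{\ell'}(y)}\|h_{y'}\|$. Expanding (1) gives

$$v_y=\|h_y\|+P_yh_y+q_y+O_b(\|h_y\|u_y^2), \tag{18}$$

$$q_y=\tfrac12\sum_{y'}\left(P_{B_R(y)\cup B_R(y')}(\hat h_y\hat h_{y'})-P_y\hat h_y\,P_{y'}\hat h_{y'}\right).$$

The sum is over nearby sites and includes $y'=y$. The last two terms of (18) are together $O_b(\|h_y\|u_y)$. For $u_y\le1$ these are Taylor estimates. For $u_y>1$ they follow from $v_y\le C\|h_y\|$.

*Large terms.* Let $v_y^\circ$ be computed from only the short terms within distance $2\ell$ of $y$. By (14),
$$\|v_y-v_y^\circ\|\le C\|h_y\|\sum_{y'\in B_{\ell'}(y)\setminus B_{2\ell}(y)}\|h_{y'}\|.$$
The two factors are independent, so this has $L^p$ norm $O_b(U_p^2/\ell^2)$.

For each nonempty $S$ entering $v_y^\circ$, the product $\prod_Sf_i$ is nonnegative and supported in $B_{3\ell}(y)$. By (3),
$$w(S)=\mu\Big(\prod_Sf_i\Big)(1+O(1/b)).$$
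The probabilities in (1) are thus independent of the spins up to a factor $1+O(1/b)$. Consequently

$$\xi_y:=\|v_y^\circ-\mu v_y^\circ\|\le C\|h_y\|/b, \tag{19}$$

however large the terms are. This is the estimate that controls antiferromagnetic bonds.

By (18) and (3), we also have $\ell^2[\xi_y]\le C_b(\delta+U_4^2)$. Split $B_{\ell'/2}$ into $O(\ell^2)$ classes, each containing $O(M^2)$ sites with independent $\xi_y$. Rosenthal's inequality for nonnegative variables gives

$$\Big\|\sum_y\xi_y\Big\|_p\le C_b(\delta+U_4^2)+CM^{2/p}b^{-1}U_p .$$

Since $M=Nb$ and $p\ge4$, this proves the bound on $U_p'$.

*The remaining bounds in (16).* By (18), $h'_z$ is the average of the $P_yh_y$, with an error whose supremum has $L^2$ norm $O_b(\zeta/\ell^2)$.

The charge is invariant under $P_y$. The quantity $\sqrt g$ is a seminorm on stationary fields and is unchanged by spatial averaging. This gives the bounds on $m'$ and $g'$. Also
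$$\operatorname{Var}\sum_{y\in B_{\ell'/2}}a(h_y)=g\,|B_{\ell'/2}|+O(\ell'\ell\,\nu^2),$$
which gives the bound on $\nu'$.

The function $[h_y]$ is symmetric. By Lemma 2, its contribution at the new scale is at most
$$C_b|m|+CM^2b^{-3}\ell^2\mu|[h_0]|.$$
This bounds $\bar U'$ and the mean part of $\delta'$.

For fixed spins, (4) bounds the $L^2$ norm of $P_y\tilde h_y$ by $C(\nu/b+\delta/b^2)/\ell^2$. Independence multiplies this by $CM\ell^2$ when we sum over $y$. This bounds the fluctuating part of $\delta'$.

A third moment of the $\tilde h_y$ vanishes unless all three sites are within distance $4\ell$. Applying (3) in each spin variable gives $\kappa'\le CM^2b^{-3}\kappa+C_b\eta^4$. All the contraction factors tend to zero as $b\to\infty$.

*Proof of (17).* We have $\varphi(P_yh_y)=\varphi(h_y)$. The constants in $\hat h$ cancel from $\varphi(q_y)$, leaving
$$\varphi(q_y)=\tfrac12\sum_{y'}\varphi(h_yh_{y'}-P_yh_y\,P_{y'}h_{y'}),$$
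which is bilinear in $h$. Its covariance with a linear term contributes $O_b(\kappa+\bar U\eta^2)$. By the two remainder bounds for (18), all other corrections contribute $O_b(\eta^4)$. ∎

### C. The domain wall free energy

From now on $b$ is fixed, and a subscript $k$ refers to the scale $\ell_k=M^k$. Put

$$\hat g_k=\frac{4x}{1+\frac{16}\pi x\ln\ell_k},\qquad \eta_k=A\left(\sqrt{\hat g_k}+x^{1/5}(2/3)^k\right),\qquad k_1=\lceil x^{-1/7}\rceil .$$

The constant $A$ is chosen below, and $x$ is taken small after all other choices. Then $\frac23\eta_k\le\eta_{k+1}\le\eta_k$, and $\eta_k^2\asymp\hat g_k$ for $k\ge k_1$.

Call scale $k$ *controlled* if the interaction is $\eta_k$-small, $\bar U\le C\eta_k^2$ and $\kappa\le C\eta_k^4$. Write $Y=\Delta_L-\Delta_L^{\rm pure}$.

**Lemma 5.** *Let $100\ell_{k'}\le L<100\ell_{k'+1}$, and suppose all scales up to $k'$ are controlled. For $k_1\le k\le k'$, put $\Lambda=L/\ell_k$ and $\eta=\eta_k$. Then $[Y]=O(\eta^2)$ and*

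$$\operatorname{Var}Y=d_L^2\left(g_k-\frac4\pi g_k^2\ln\Lambda\right)+O(\eta^4)+O_\Lambda(\eta^5). \tag{20}$$

*Only the constant in the last error depends on $\Lambda$.*

*Proof.* *Reduction to scale $k$.* On the torus, keep at scale $j$ only the terms with $n\ell_j\le L/10$. Apply (1) to this finite family. Then replace each $v_i^{\mathcal A}$ by $v_i^{(nN/2)}$, with $n=\lfloor L/(10\ell_{j+1})\rfloor$. Up to a constant, the result is the sum of the terms kept at scale $j+1$. The constant is the same on both tori.

By (12), the error has $L^5$ norm at most $(L/\ell_j)^2\eta_j^{100n}$. Here $n\ge10M^{k-1-j}$ and $\eta_j\le(3/2)^{k-j}\eta$, so these errors sum to $O_\Lambda(\eta^{10})$. Dropping the tails at scale $k$, we obtain

$$Y=\ln\langle e^H\rangle_+-\ln\langle e^H\rangle_-+O_\Lambda(\eta^{10})\quad\text{in }L^5,\qquad H=\sum_zh_z .$$

Let $D$ denote the difference of a quantity between the two tori, and let semicolons denote thermal cumulants. Define

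$$Y_1=D\langle\tilde H\rangle,\qquad Y_2=\tfrac12D\langle\tilde H;\tilde H\rangle,\qquad Y_3=D\langle[H];\tilde H\rangle+\tfrac16D\langle\tilde H;\tilde H;\tilde H\rangle .$$

The function $\ln\langle e^H\rangle$ is bounded by $\|H\|$. The remainder after its Taylor polynomial of degree $j\le3$ is $O(\|H\|^{j+1})$. Five moments therefore suffice to give

$$\operatorname{Var}Y=[Y_1^2]+2[Y_1Y_2]+\operatorname{Var}Y_2+2[Y_1Y_3]+O_\Lambda(\eta^5),$$

$$[Y]=D\langle[H]\rangle+[Y_2]+O_\Lambda(\eta^3). \tag{21}$$

Taking $k=k'$, where $\Lambda$ is bounded, gives $[Y]=O(\eta_{k'}^2)$. This proves the first assertion.

*The term $[Y_1^2]$.* Put $\varphi(f)=L\,D\langle f\rangle-d_La(f)$. Then
$$[Y_1^2]=d_L^2g_k+g_k(\varphi,\varphi+2d_La).$$
By (11) and (17), the last expression changes by $O(\eta_j^4\ell_j/L)$ at step $j$. Its initial value is $O(\eta_0^2/L)$. Since $M$ is large and $k\ge k_1$, the total is $O(\eta^4)$.

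For the other terms we measure lengths in units of $\ell$. We write $\int dz$ for $\ell^{-2}\sum_z$, multiply each $h_z$ by $\ell^2$, and divide the charge by $\ell$. The torus now has area $\Lambda^2$, and each $h_z$ has size $\eta$.

Let $f,f'$ be centered local functions of unit size at distance $r$. For large $r$, take conditional expectations in disjoint boxes of radius proportional to $r$. Lemma 2, (7), (10) and (11) then give

$$\langle f;f'\rangle_\pm=\frac{a(f)a(f')}{\pi^2r^2}+O\!\left(\frac1{r^3}+\frac1{r\Lambda}\right), \tag{22}$$

$$D\langle f;f'\rangle=O\!\left(\frac1{\Lambda r^2}+\frac1{\Lambda^2}\right). \tag{23}$$

Indeed, the product of the two conditional expectations has size $O(r^{-2})$ and radius $O(r)$. Its $\mu$-mean is given by (7), and its charge is $O(r^{-2})$ by (10). If $f$ is symmetric, its conditional expectation is $O(|a(f)|/r+r^{-3})$, so

$$D\langle f;f'\rangle=O\big(\Lambda^{-1}(|a(f)|/r+r^{-3})\big). \tag{24}$$

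For bounded $r$, the covariance is $O(1)$ and its difference is $O(1/\Lambda)$. When $r\asymp\Lambda$, the bounds follow directly from Lemma 2.

*The terms containing $Y_2$.* In $[Y_1Y_2]$, only three mutually close sites contribute. Hence $[Y_1Y_2]=O(\Lambda^2\Lambda^{-2}\kappa)=O(\eta^4)$.

In $\operatorname{Var}Y_2$, the four sites form two close pairs. By (23) it is
$$O(\eta^4)\,\Lambda^2\int\left(\frac1{\Lambda(1+r)^2}+\frac1{\Lambda^2}\right)^2d^2r=O(\eta^4).$$

*The term $[Y_1Y_3]$.* A fourth-order disorder moment is a sum of three pairings and a fourth cumulant. The cumulant requires four close sites and contributes $O(\Lambda^2\Lambda^{-2}\eta^4)$. Define the deterministic functions

$$\Phi^\pm=[\langle\tilde H\rangle_\pm\tilde H],\qquad \Phi=\Phi^+-\Phi^-,\qquad \Theta=[H]+\tfrac12[\tilde H^2].$$

Using $\langle\Phi;\tilde H;\tilde H\rangle=\langle\Phi;\tilde H^2\rangle-2\langle\tilde H\rangle\langle\Phi;\tilde H\rangle$, we obtain

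$$[Y_1Y_3]=D\langle\Theta;\Phi\rangle-\langle\Phi;\Phi^+\rangle_++\langle\Phi;\Phi^-\rangle_-+O(\eta^4). \tag{25}$$

Each of these functions is an integral of translates of a local density, which we center. By (11), the density of $\Phi^\pm$ has size $O(\eta^2/\Lambda)$ and charge $e_\pm g_k/\Lambda+O(\eta^2/\Lambda^2)$. Integrating (22) gives

$$\langle\Phi;\Phi^\pm\rangle_\pm=\frac2\pi d_Le_\pm g_k^2\ln\Lambda+O(\eta^4).$$

The density of $\Theta$ is symmetric and has size $O(\eta^2)$. Call its charge $a_\Theta$. Since $[\langle\tilde H\rangle_\pm^2]=O(\eta^2)$, equations (21) and (11) give
$$[Y]=d_L\Lambda a_\Theta+O(\eta^2)+O_\Lambda(\eta^3).$$
We already know that $[Y]=O(\eta^2)$. Therefore $a_\Theta=O(\eta^2/\Lambda)+O_\Lambda(\eta^3)$.

Integrating (24) now gives $D\langle\Theta;\Phi\rangle=O(\eta^4)+O_\Lambda(\eta^5)$. Thus (25) equals $-\frac2\pi d_L^2g_k^2\ln\Lambda$ within the errors of (20). ∎

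### D. Tuning the temperature

By (16), there is a constant $C_*$ such that $|m'-Mm|\le C_*\eta^2$ for every $\eta$-small interaction.

**Lemma 6.** *Choose $A$ large and then $x$ small. If $|m_j|\le C_*\eta_j^2$ for all $j\le k$, then all scales $j\le k+1$ are controlled. Moreover $g_j/\hat g_j\to1$ as $x\to0$, uniformly in $k_1\le j\le k+1$. If the hypothesis holds for every $k$, then also $g_j/\hat g_j\to1$ as $j\to\infty$ at fixed $x$.*

*Proof.* Initially $m_0=2(\beta(1-2x)-K)$, so the hypothesis gives $\beta-K=O(x^{2/5})$. Also $U_p=O(x^{1/p})$, $\bar U=O(|m_0|)$, and $g,\kappa=O(x)$.

We argue by induction, together with the assertion $g_j\le C_2\hat g_j$ for a constant $C_2$ independent of $A$. For a large constant $C_3$, the quantity $E_p=U_p+C_3\delta+C_3^2\nu$ is comparable to $U_p$. By (16),

$$E_p'\le\tfrac12E_p+C(\sqrt g+|m|+\eta^{10}). \tag{26}$$

For large $A$ this gives $U_5\le\eta_j$. The tails are controlled by (15). The bounds on $\bar U$ and $\kappa$ follow from (16), because $(2/3)^4>1/10$. It remains to follow $g$.

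*Scales $j\le2k_1$.* Equation (26) gives $U_4\le C2^{-j}x^{1/4}+x^{1/3}$. Summing the increments in (16), for $j_0\le j\le2k_1$ we get

$$|\sqrt{g_j}-\sqrt{g_{j_0}}|\le C4^{-j_0}\sqrt x+O(k_1x^{2/3})=(C4^{-j_0}+o(1))\sqrt x. \tag{27}$$

Taking $j_0=0$ fixes $C_2\ge2$.

At fixed $j_0$, each term depends on finitely many couplings, and continuously on $\beta$. There are two bonds per site, so $g_{j_0}/x\to2\alpha_{j_0}^2$ as $x\to0$. Here $\alpha_j=\sum_za(h_z)$ is computed at scale $j$, with $\beta=K$ and a single antiferromagnetic bond $e$.

In that environment all nonzero terms lie within distance $2\ell$ of one another, so no tails arise. By (19), $\sum_z\|h_z\|\le C(C/b)^j$. The transformation preserves the ratio $a(e^H)/\mu(e^H)$. Initially $e^H\propto e^{-2Ks_e}=1/\sqrt2-\epsilon_e$, so the ratio is $-\sqrt2$. By (3),

$$\alpha_j=-\sqrt2+O\big(M^j(C/b)^{2j}\big)\longrightarrow-\sqrt2,$$

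since $b$ is large. Letting $x\to0$ and then $j_0\to\infty$ in (27) gives $g_j=(4+o(1))x$ for $k_1\le j\le2k_1$.

*Later scales.* Take $L=100\ell_{j+n}$ and compute $\operatorname{Var}Y$ from (20) at both scales $j$ and $j+n$. This gives

$$g_{j+n}=g_j-\frac4\pi g_j^2\,n\ln M+O(\eta_j^4)+O_n(\eta_j^5).$$

As long as $\frac12\le g_j/\hat g_j\le2$, it follows that

$$\frac1{g_{j+n}}-\frac1{g_j}=\frac4\pi n\ln M+O(1)+O_n(\eta_j). \tag{28}$$

The main term is exactly $1/\hat g_{j+n}-1/\hat g_j$. Within a block of $n$ steps, (17) shows that $1/g$ changes by $O(n)$.

Choose $n$ large and then $x$ small. Summing (28) from $k_1$ keeps $g/\hat g$ in $[\frac12,2]$, which closes the induction. Since $n$ is arbitrary, the same sum gives uniform convergence as $x\to0$.

At fixed $x$ we have $\eta_j\to0$, so (28) applies for every $n$ once $j$ is large. Hence $\limsup_j|1/g_j-1/\hat g_j|/j\le C/n$ for every $n$. This gives the last assertion. ∎

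*Proof of the Theorem.* We construct nested compact intervals $I_k$ of values of $\beta$. On $I_k$ the hypothesis of Lemma 6 holds, and $m_k$ takes both values $\pm C_*\eta_k^2$. The formula for $m_0$ gives $I_0$.

Where $m_k=\pm C_*\eta_k^2$, we have
$$\pm m_{k+1}\ge(M-1)C_*\eta_k^2>C_*\eta_{k+1}^2.$$
Continuity therefore gives $I_{k+1}\subset I_k$. Choose $\beta(x)\in\bigcap_kI_k$. Then $\beta(x)=K+O(x^{2/5})$, and all scales are controlled.

Lemma 5 with $k=k'$ gives $[Y]=O(\hat g_k)$ and $\operatorname{Var}Y=d_L^2g_k+O(\hat g_k^2)$. Together with Lemma 6, this proves statements 1 and 3 and the variance in statement 2.

For the limit law, fix $\Lambda_0$ large and take the largest $k$ with $\Lambda=L/\ell_k\ge\Lambda_0$. Then $Y=Y_1+O_\Lambda(\eta_k^2)$ in $L^2$, and
$$[Y_1^2]=d_L^2g_k+O(\eta_k^4)\asymp\eta_k^2.$$
Group the sum $Y_1$ into $O(\Lambda^2)$ cells of side about $\ell_k$. The summands are centered and have a bounded range of dependence in cell units. By (11), each has $L^3$ norm $O(\eta_k/\Lambda)$.

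For such a field, the Kolmogorov distance of the standardized sum to a Gaussian is bounded by a constant times the sum of the standardized third absolute moments [15]. This bound is $O(1/\Lambda_0)$. Let $L\to\infty$ and then $\Lambda_0\to\infty$. ∎

## V. Conclusion

At every sufficiently small fixed concentration of antiferromagnetic bonds, there is a temperature at which the effective interaction tends to zero and the domain wall free energy tends to its Onsager value. The relative fluctuation studied in [3] obeys

$$\frac{\sqrt{\operatorname{Var}\Delta_L}}{[\Delta_L]}\sim\frac{d\sqrt\pi}{2\ln(1+2^{3/4})}\,\frac1{\sqrt{\ln L}}=\frac{1.029\ldots}{\sqrt{\ln L}} .$$

The decay thus contains no power of $L$, as the field theory of [2] predicts. In statement 3 the logarithm first enters at order $x^2$, beyond the reach of a single-bond calculation. It dominates once $\ln L$ exceeds about $\pi/(16x)$.

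The point $\beta(x)$ is critical in the sense of the domain wall renormalization group: the stiffness has a finite nonzero limit there. We have not proved that this point is unique or that spontaneous magnetization sets in at it. We have also not estimated $x_0$.
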